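\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
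\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Torsion exceptional objects on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any smooth projective surface, every torsion exceptional object deforms to a shifted line bundle on a $(-1)$-curve, and every admissible subcategory with proper support deforms to one generated by line bundles on disjoint $(-1)$-curves. We also describe the structure before deformation. Every exceptional object, torsion or not, is locally a sum of shifts of the structure sheaves of the surface and of a nested sequence of divisors. In an admissible subcategory with proper support, all cohomology sheaves are pure and are generated by a single rigid sheaf.
\end{abstract}
\subjclass[2020]{14F08, 14J26}
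\keywords{derived categories, exceptional objects, rigid sheaves, admissible subcategories}
\maketitle

\section{Introduction}
\noindent The ground field is $\bC$. Let $X$ be a smooth projective surface and $D(X)$ its bounded derived category of coherent sheaves. An object $E\in D(X)$ is \emph{exceptional} if $\bigoplus_i\Hom(E,E[i])=\bC\cdot\mathrm{id}$, and \emph{torsion} if its support is not all of $X$. A subcategory has \emph{proper support} if all its objects are supported on one proper closed subset.

By Kuleshov and Orlov \cite{KO}, the exceptional objects on a del Pezzo surface are the shifts of exceptional bundles and of line bundles on $(-1)$-curves. When $(-2)$-curves are present, spherical twists produce further examples. This led to the following conjecture.

\begin{conj}[{\cite[Conjecture 1.1]{CJ}, cf.\ \cite{OU}}]\label{conj}
On a weak del Pezzo surface, every exceptional object is carried by an autoequivalence to a vector bundle or to a line bundle on a $(-1)$-curve.
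\end{conj}

Cao and Jiang \cite{CJ} proved this for torsion sheaves on weak del Pezzo surfaces of Type A and degree greater than two. Ishii, Okawa and Uehara \cite{IOU} proved it for all objects on $\bF_2$. Both proofs depend on explicit knowledge of the rigid sheaves on particular configurations of curves, and Cao and Jiang asked for a systematic method that does not require such lists.

For a general surface much less is known. Pirozhkov \cite{P2} showed that if an admissible subcategory is supported on a curve, then all components of that curve are rational, at least one has negative canonical degree, and at least one has negative self-intersection. Hochenegger and Ploog \cite{HP} studied the divisors whose structure sheaves are exceptional.

In this article we make no assumption on the surface or on the configuration of curves, and we allow arbitrary complexes. In this generality a torsion exceptional object need not come from a $(-1)$-curve by spherical twists, even if pull-backs along blow-ups are also allowed (Example \ref{ex557}). The expected classification does hold after a deformation of the surface.

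\begin{thm}\label{main1}
Let $X$ be a smooth projective surface and $\cA\subset D(X)$ an admissible subcategory with proper support. There are a smooth connected pointed curve $(S,0)$, a smooth projective family $\cX\to S$ with $\cX_0=X$, and an $S$-linear admissible subcategory $\fA\subset D(\cX)$ with $\fA_0=\cA$, such that for very general $s\in S$
$$
\fA_s=\langle \OO_{C_1}(k_1),\ldots,\OO_{C_n}(k_n)\rangle
$$
for some pairwise disjoint $(-1)$-curves $C_1,\dots,C_n\subset\cX_s$, $n\geq0$, and integers $k_i$. Likewise, every torsion exceptional object on $X$ deforms to a shift of a line bundle on a $(-1)$-curve.
\end{thm}

Recall that a \emph{phantom} is a non-zero admissible subcategory with $K_0=0$.

\begin{cor}\label{cor phantom}
Let $\cA\subset D(X)$ be a non-zero admissible subcategory whose Hochschild cohomology group $\mathrm{HH}^{-1}(\cA)$ vanishes. If $\cA$ has proper support, or if $p_g(X)>0$, then $K_0(\cA)\otimes\mathbb Q\neq0$.
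\end{cor}

The condition $\mathrm{HH}^{-1}=0$ is intrinsic to $\cA$ with its enhancement. By \cite{Ku3} it holds for the orthogonal of any exceptional collection of positive height, in particular for Krah's phantom \cite{Krah}. So no such phantom embeds in a blow-up of a K3 or abelian surface, whatever the configuration of infinitely near points.

Theorem \ref{main1} follows from two structure theorems which require no deformation. For $F\in D(X)$ we write $\HH(F)=\bigoplus_n\HH^n(F)$ for the sum of its cohomology sheaves.

\begin{thm}\label{main2}
Let $E$ be an exceptional object on a smooth projective surface $X$.
\begin{enumerate}
\item There are an integer $r\geq0$ and effective divisors $D_1\geq\dots\geq D_m>0$, $m\geq0$, such that for every $x\in X$
$$
E_x\cong\bigoplus_{i=1}^r\OO_{X,x}[a_i]\oplus\bigoplus_{j=1}^m\OO_{D_j,x}[b_j]
$$
for some integers $a_i,b_j$, which may depend on $x$.
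\item Every component of $D_1$ is a smooth rational curve of negative self-intersection.
\item If $E$ is torsion, then $\sum_{j=1}^m(2j-1)\,K_X\cdot D_j=-1$.
\item The sheaf $\HH(E)$, without its grading, determines $E$ up to shift. A sheaf $R$ is of the form $\HH(E)$ for an exceptional object $E$ if and only if $\Ext^1(R,R)=0$ and there is $e\in\Ext^2(R,R)$ for which
$$
\End(R)/\bC\cdot\mathrm{id}\longrightarrow\Ext^2(R,R),\qquad f\mapsto fe-ef,
$$
is bijective.
\end{enumerate}
\end{thm}

\begin{thm}\label{main3}
Let $\cA\subset D(X)$ be an admissible subcategory with proper support.
\begin{enumerate}
\item For every $F\in\cA$, the sheaf $\HH(F)$ has no non-zero subsheaf of finite length.
\item There is $P\in\cA$ such that, with $T=\HH(P)$, for every $F\in\cA$ we have $\Ext^1(T,\HH(F))=0$ and $\HH(F)$ is a quotient of a sum of copies of $T$.
\item The support of $\cA$ is a union of smooth rational curves of negative self-intersection.
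\end{enumerate}
\end{thm}

The idea of the proofs is as follows. For objects supported on a curve, the vanishing of a global Ext group forces the local Ext sheaf to have no subsheaf of finite length. We show by a length count that this local condition is very strong (Propositions \ref{prop diag} and \ref{prop tensor}). It replaces any case-by-case study of the support.

The rigidity of $\HH(E)$, which is our starting point, goes back to \cite{KO, IU, IOU}. The first length count is suggested by the description of the sheets of $\mathfrak{gl}_n$, that is, of families of matrices with centralizers of constant dimension \cite{BK}. The second is in the spirit of Auslander's results on torsion in tensor products \cite{Au}.

These results fall short of a classification up to mutation on $X$ itself. We do not prove that every admissible subcategory with proper support is generated by an exceptional collection, and we do not exclude phantoms with $\mathrm{HH}^{-1}\neq0$. Generation by exceptional collections is asserted in \cite{Kr} for subcategories supported on exceptional loci. However, the splitting lemma used there \cite[Lemma 2.1]{Kr} would also rule out Krah's phantom, so we do not rely on it.

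\medskip
\noindent{\bf Notation and Conventions.}
Throughout, $X$ is a connected smooth projective surface, $\omega=\OO_X(K_X)$, and sheaves are coherent. We put $\Hom^\bullet(F,G)=\bigoplus_i\Hom(F,G[i])$ and $h^i(F,G)=\dim\Hom(F,G[i])$. A sheaf $R$ is \emph{rigid} if $h^1(R,R)=0$. A torsion sheaf or module is \emph{pure} if it has no non-zero subobject of finite length. Tensor products of complexes are derived.

\section{Preliminaries}

\subsection{Complexes on a surface}
The truncations of $F\in D(X)$ give classes $e^n\in\Ext^2(\HH^n(F),\HH^{n-1}(F))$. Let $e_F\in\Ext^2(\HH(F),\HH(F))$ be their sum.

\begin{lem}[{\cite[Section 3]{IU}}]\label{lem ss}
\begin{enumerate}
\item An object $F$ is determined up to isomorphism by the data $(\HH^n(F),e^n)_n$, and all such data occur.
\item For $F,G\in D(X)$, define
$$
d\colon\Hom(\HH(F),\HH(G))\to\Ext^2(\HH(F),\HH(G)),\qquad d(f)=fe_F-e_Gf.
$$
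The natural map $\Hom^\bullet(F,G)\to\Hom(\HH(F),\HH(G))$ has image isomorphic to $\ker d$. Its kernel is an extension of $\Ext^1(\HH(F),\HH(G))$ by $\coker d$.
\end{enumerate}
\end{lem}

Part (2) is the spectral sequence with $E_2^{p,q}=\bigoplus_n\Ext^p(\HH^n(F),\HH^{n+q}(G))$. Its only differential becomes $d$ after changing the signs of homogeneous components. In particular, if $E$ is exceptional, then $\HH(E)$ is rigid.

If $F$ or $G$ is torsion, the sheaves $\sExt^i(F,G)$ have support of dimension at most one. So there are exact sequences
\begin{equation}\label{eq lg}
0\to H^1(\sExt^{i-1}(F,G))\to\Hom(F,G[i])\to H^0(\sExt^i(F,G))\to0 .
\end{equation}

\subsection{Rigid sheaves}

\begin{lem}[{Mukai's lemma, \cite[Lemma 2.2]{KO}}]\label{lem Mukai}
Let $0\to R'\to R\to R''\to0$ be exact with $R$ rigid and $h^0(R',R'')=h^2(R'',R')=0$. Then $R'$ and $R''$ are rigid.
\end{lem}

By Serre duality $h^2(R'',R')=h^0(R',R''\otimes\omega)$. So the lemma applies when $R'$ is the maximal subsheaf of dimension at most $0$ or at most $1$. It also applies when $R'$ is the maximal subsheaf supported on a given closed set.

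\begin{lem}[{cf.\ \cite[Section 2.2]{Kul}}]\label{lem basic}
Let $R$ be rigid with torsion subsheaf $R_t$. Then $R_t$ is rigid and pure, and $R/R_t$ is locally free.
\end{lem}
\begin{proof}
A non-zero sheaf $Q$ of finite length has $\chi(Q,Q)=0$, so it is not rigid. By Lemma \ref{lem Mukai}, it follows that $R_t$ is rigid and pure, and that $V=R/R_t$ is rigid.

Let $Q=V^{**}/V$. Since $V$ is rigid, every map $V\to Q$ lifts to a map $V\to V^{**}$, and this extends to $V^{**}$. Hence $\Hom(V^{**},Q)\to\Hom(V,Q)$ is onto, and $\Ext^1(Q,Q)$ injects into $\Ext^1(V^{**},Q)=0$. So $Q=0$.
\end{proof}

\subsection{Admissible subcategories}
We use two results of Pirozhkov.

\begin{lem}\label{lem Pir}
Let $\cA\subset D(X)$ be a non-zero admissible subcategory whose support $Z$ is a curve.
\begin{enumerate}
\item {\rm\cite[Theorem 1.1]{P2}} Some component $C$ of $Z$ has $K_X\cdot C<0$.
\item {\rm\cite[Proposition 5.7]{P1}} If $Z$ is a $(-1)$-curve, then $\cA$ is generated by one exceptional object.
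\end{enumerate}
\end{lem}

If $Z$ is disconnected, then $\cA$ is the direct sum of admissible subcategories supported on the connected components of $Z$.

\begin{lem}\label{lem family}
Let $\cX\to S$ be a smooth projective morphism to a smooth variety.
\begin{enumerate}
\item {\rm\cite{BOR}} A semiorthogonal decomposition of a fibre $D(\cX_0)$ extends to an $S$-linear one, after replacing $S$ by an \'etale neighbourhood of $0$.
\item {\rm\cite{Ku2}} An $S$-linear decomposition induces decompositions after base change. Its projection functors are given by kernels on $\cX\times_S\cX$, compatibly with base change.
\item {\rm\cite{Ku1}} If $\mathcal K$ is the kernel of the projection onto an admissible subcategory $\cA\subset D(X)$, then $\mathrm{HH}^i(\cA)=\Hom(\mathcal K,\mathcal K[i])$.
\end{enumerate}
\end{lem}

\subsection{An inequality for minors}\label{subsec minors}
Let $O=\OO_{X,x}$, with maximal ideal $\mathfrak m$, and let $u\in\mathfrak m\setminus\mathfrak m^2$. Then $\bar O=O/u$ is a discrete valuation ring. The letter $\fp$ will run over the height one primes of $O$ other than $(u)$, and we put $i_\fp=\len O/(\fp,u)$. Let $N$ be a finitely generated torsion module with $N_{(u)}=0$, and let $N[u]$ be the kernel of $u$ on $N$. The associativity formula for multiplicities gives
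\begin{equation}\label{eq mult}
\len N/uN-\len N[u]=\sum_\fp i_\fp\len N_\fp .
\end{equation}
Moreover, $N$ is pure if and only if $N[u]=0$.

Let $\varphi$ be a matrix of rank $n$ over $O$. We call $u$ \emph{general} for $\varphi$ if $\varphi$ still has rank $n$ over $\bar O$. Such a $u$ exists for any finite set of matrices. For $k\leq n$ let $I_k(\varphi)$ be the ideal of $k\times k$ minors, and let $\bar\delta_k$ and $\delta_k^\fp$ be its orders in $\bar O$ and in $O_\fp$. Thus $\bar\delta_k$ is the sum of the $k$ smallest exponents of the elementary divisors of $\varphi$ over $\bar O$, and similarly for $\delta_k^\fp$.

\begin{lem}\label{lem minors}
If $u$ is general for $\varphi$, then $\bar\delta_k\geq\sum_\fp i_\fp\delta_k^\fp$. Equality holds if and only if $I_k(\varphi)$ is principal.
\end{lem}
\begin{proof}
Write $I_k(\varphi)=gJ$, where $g$ is the greatest common divisor of the minors. By \eqref{eq mult} for $N=O/g$, the order of $g$ in $\bar O$ is $\sum_\fp i_\fp\delta_k^\fp$. The order of $J$ in $\bar O$ is zero if and only if $J=O$.
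\end{proof}

\section{Examples}
\noindent We illustrate Theorem \ref{main2}, and show that the deformation in Theorem \ref{main1} cannot be replaced by twists and blow-ups.

\begin{example}
Let $C_1\cup C_2\cup C_3$ be a chain of $(-2)$-curves and $D$ a $(-1)$-curve meeting the chain once, on $C_2$. The structure sheaf of $D_1=D+C_1+2C_2+C_3$ is exceptional \cite[Example 3.2]{CJ}. Here $m=1$, and Theorem \ref{main2}(3) says that $K_X\cdot D_1=-1$. So the divisors $D_j$ need not be reduced.
\end{example}

\begin{example}\label{ex557}
Let $Y$ be any smooth projective surface. Blow up a point of $Y$, with exceptional curve $e$, and let $\pi$ be the blow-up of two distinct points $x_1,x_2\in e$. The resulting surface $X$ contains a $(-3)$-curve $C_0$ meeting two disjoint $(-1)$-curves $C_1$ and $C_2$.

Put $L=\pi^*\OO_e(-1)$ and $S_l=\OO_{C_l}(-1)$ for $l=1,2$. Then $(S_1,S_2,L)$ is an exceptional collection. Since $R\pi_*(S_l\otimes\omega)=\OO_{x_l}[-1]$, Serre duality gives $\Hom^\bullet(S_l,L)=\bC\oplus\bC[-1]$. We mutate twice:
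\begin{align*}
F_l&=\Cone\big(S_l\to L\oplus L[1]\big),\\
E&=\Cone\Big(L\to\bigoplus_{l=1,2}\Hom^\bullet(L,F_l)^\vee\otimes F_l\Big).
\end{align*}
Then $E$ is a torsion exceptional object, and $\dim\Hom^\bullet(L,F_l)=2$.

Away from $C_l$ we have $F_l=L\oplus L[1]$. As $C_1\cap C_2=\emptyset$, the map defining $E$ is locally split injective. Near a general point of $C_l$ the map $S_l\to L$ is an isomorphism, so $F_l\cong L[1]$ there. Hence $E$ is a sum of $4+4-1=7$ shifts of $L$ near a general point of $C_0$. It is a sum of $2+4-1=5$ shifts of $L$ near a general point of $C_1$ or $C_2$. Therefore
$$
D_1=\dots=D_5=C_0+C_1+C_2,\qquad D_6=D_7=C_0,
$$
and Theorem \ref{main2}(3) is the identity $5^2+5^2-7^2=1$.

The total dimension of the derived fibre of $E$ is $10$ at a general point of $C_l$, and $14$ at $C_l\cap C_0$. So no twist of $E$ by a line bundle is pulled back from the contraction of $C_l$.

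Now let $Y$ be an abelian surface. Then $C_0,C_1,C_2$ are the only rational curves on $X$. We claim that $X$ has no spherical object $\alpha$. Otherwise $R=\HH(\alpha)$ satisfies $R\otimes\omega\cong R$, so $h^0(R,R)=h^2(R,R)$. In Lemma \ref{lem ss} we then have $\dim\ker d=\dim\coker d\geq1$. As $\dim\Hom^\bullet(\alpha,\alpha)=2$, the sheaf $R$ is rigid. Since $R\otimes\omega\cong R$, it is torsion and every curve in its support has canonical degree zero. This contradicts Proposition \ref{prop rigid} below.

Thus $E$ cannot be obtained from a line bundle on a $(-1)$-curve by spherical twists, shifts, tensor products with line bundles, and pull-backs along birational morphisms.
\end{example}

\section{A normal form for rigid sheaves}
\noindent We keep the notation of Subsection \ref{subsec minors}.

\begin{prop}\label{prop diag}
Let $M$ be a finitely generated pure torsion $O$-module such that $\Ext^1_O(M,M)$ is pure. Then $M\cong\bigoplus_jO/(f_j)$, where $f_{j+1}$ divides $f_j$ for every $j$.
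\end{prop}
\begin{proof}
Assume $M\neq0$. It has depth one, so $M=\coker\varphi$ for an $n\times n$ matrix $\varphi$ with $\det\varphi\neq0$. The module $N=\Ext^1_O(M,M)$ is the cokernel of
$$
\mathrm{Mat}_n(O)^{\oplus2}\to\mathrm{Mat}_n(O),\qquad(A,B)\mapsto\varphi A+B\varphi .
$$
Formation of this cokernel commutes with base change. Over a discrete valuation ring where $\varphi$ has exponents $\lambda_1\leq\dots\leq\lambda_n$, with partial sums $\delta_k$, its length is
$$
\sum_{a,b}\min(\lambda_a,\lambda_b)=\delta_n+2\sum_{k<n}\delta_k .
$$
Choose $u$ general for $\varphi$. Since $N$ is pure, \eqref{eq mult} gives
$$
\bar\delta_n+2\sum_{k<n}\bar\delta_k=\sum_\fp i_\fp\Big(\delta_n^\fp+2\sum_{k<n}\delta^\fp_k\Big).
$$
So equality holds in Lemma \ref{lem minors} for every $k$.

In particular $I_1(\varphi)$ is principal. As $O$ is local, it is generated by an entry $g$ of $\varphi$. Row and column operations turn $\varphi$ into $(g)\oplus\varphi'$, where $g$ divides all entries of $\varphi'$. The summand $\coker\varphi'$ of $M$ again satisfies the hypotheses, and we conclude by induction on $n$.
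\end{proof}

The modules $O$ and $O/(f)$ have local endomorphism rings. By the Krull--Schmidt--Azumaya theorem, a direct summand of a finite sum of such modules is isomorphic to the sum of some of them, and the decomposition is unique.

\begin{prop}\label{prop rigid}
Let $R$ be a rigid sheaf of rank $r$ on $X$.
\begin{enumerate}
\item There are effective divisors $D_1\geq\dots\geq D_m>0$ such that $R$ is locally isomorphic to $\OO_X^{\oplus r}\oplus\bigoplus_j\OO_{D_j}$.
\item Every component of $D_1$ is a smooth rational curve of negative self-intersection.
\item If $r=0$, then $H^1(\sEnd R)=H^1(\sEnd R\otimes\omega)=0$ and
$$
h^0(R,R)-h^2(R,R)=-\sum_j(2j-1)\,K_X\cdot D_j .
$$
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem basic} we may assume that $R$ is a pure torsion sheaf.

(1) By \eqref{eq lg}, the sheaf $\sExt^1(R,R)$ has no global sections, so it is pure. Hence Proposition \ref{prop diag} applies at every point. For each curve $C$, let $\lambda_{C,1}\geq\lambda_{C,2}\geq\cdots$ be the exponents of the elementary divisors of $R$ at the generic point of $C$, and put $D_j=\sum_C\lambda_{C,j}C$. The orders of the functions $f_j$ along $C$ are non-increasing in $j$, so they equal the $\lambda_{C,j}$. Thus $f_j$ is a local equation of $D_j$.

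(2) Let $C$ be a component of $D_1$. Let $R_C$ be the quotient of $R$ by its maximal subsheaf supported on the other components. It is rigid by Lemma \ref{lem Mukai}. So
$$
-c_1(R_C)^2=\chi(R_C,R_C)>0,
$$
which gives $C^2<0$.

By (1), $R_C$ is locally isomorphic to $\bigoplus_j\OO_{\lambda_jC}$ with $\lambda_1\geq\lambda_2\geq\cdots$. Hence $V=\mathcal I_C^{\lambda_1-1}R_C$ is a non-zero locally free $\OO_C$-module, and the restriction $\sEnd R_C\to\sEnd V$ is onto. Composing with the trace gives a surjection $\sEnd R_C\to\OO_C$. By \eqref{eq lg} we have $H^1(\sEnd R_C)=0$. So $H^1(\OO_C)=0$, and $C\cong\bP^1$.

(3) The groups $H^1(\sEnd R)$ and $H^1(\sEnd R\otimes\omega)$ inject into $\Ext^1(R,R)$ and into its dual $\Ext^1(R,R\otimes\omega)$. So they vanish, and
$$
h^0(R,R)-h^2(R,R)=\chi(\sEnd R)-\chi(\sEnd R\otimes\omega)=-K_X\cdot c_1(\sEnd R).
$$
By (1), $c_1(\sEnd R)=\sum_{j,l}\min(D_j,D_l)=\sum_j(2j-1)D_j$.
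\end{proof}

\section{Admissible subcategories with proper support}
\noindent An admissible subcategory is not known in advance to contain an exceptional object. We produce an object with rigid cohomology from the following local statement.

\begin{prop}\label{prop tensor}
Let $F$ and $G$ be bounded complexes of finitely generated free $O$-modules. Suppose that $\HH(G)$ is torsion and $\HH(F)$ is not. If $\HH(F\otimes G)$ is pure, then $\HH(G)$ is pure.
\end{prop}
\begin{proof}
Regard the differentials of $G$ and $F$ as single square matrices, of ranks $n$ and $n'$. Choose $u$ general for both. For $N=G$ or $N=F\otimes G$, put
$$
\varepsilon(N)=\len\HH(N\otimes\bar O)-\sum_\fp i_\fp\len\HH(N)_\fp .
$$
The first term equals $\len\HH(N)/u\HH(N)+\len\HH(N)[u]$. So \eqref{eq mult} gives
$$
\varepsilon(N)=2\len\HH(N)[u].
$$
Let $\rho>0$ be the rank of $\HH(F)$. It suffices to show that $\varepsilon(F\otimes G)\geq\rho\,\varepsilon(G)$.

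Let $V$ be one of the discrete valuation rings $\bar O$ and $O_\fp$. Over $V$, the complex $G$ is a sum of shifts of complexes $[V\to V]$, with exponents $\lambda_1\leq\dots\leq\lambda_n$. The complex $F$ is a sum of $\rho$ shifts of $V$ and of such two-term complexes, with exponents $\mu_1\leq\dots\leq\mu_{n'}$. Hence, over $V$,
$$
\len\HH(F\otimes G)=\rho\len\HH(G)+2\Phi(\lambda,\mu),\qquad\Phi(\lambda,\mu)=\sum_{a,b}\min(\lambda_a,\mu_b).
$$
Write $\bar\lambda,\bar\mu$ for the exponents over $\bar O$ and $\lambda^\fp,\mu^\fp$ for those over $O_\fp$. It remains to show that
\begin{equation}\label{eq Phi}
\Phi(\bar\lambda,\bar\mu)\geq\sum_\fp i_\fp\,\Phi(\lambda^\fp,\mu^\fp).
\end{equation}

Put $s_a=\#\{b:\bar\lambda_a\leq\bar\mu_b\}$ and $t_b=\#\{a:\bar\mu_b<\bar\lambda_a\}$. Consider the linear form
$$
\Lambda(\lambda,\mu)=\sum_as_a\lambda_a+\sum_bt_b\mu_b .
$$
It is obtained from $\Phi$ by replacing each minimum by one of its two arguments. So $\Lambda\geq\Phi$ everywhere, with equality at $(\bar\lambda,\bar\mu)$. The sequences $s_a$ and $t_b$ are non-negative and non-increasing. Hence $\Lambda$ is a non-negative combination of the partial sums of $\lambda$ and of $\mu$. Lemma \ref{lem minors} now gives
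$$
\Lambda(\bar\lambda,\bar\mu)\geq\sum_\fp i_\fp\,\Lambda(\lambda^\fp,\mu^\fp),
$$
and \eqref{eq Phi} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(1) Consider the triangle $B\to\OO_X\to A$ with $A\in\cA$ and $B\in{}^\perp\cA$. As $A$ is torsion, $B$ is not. For $F\in\cA$ we have $\Hom^\bullet(B,F)=0$. By \eqref{eq lg}, the cohomology sheaves of $B^\vee\otimes F$ have no global sections, so they are pure. Proposition \ref{prop tensor} shows that $\HH(F)$ is pure.

(2) Let $M$ be a smooth ample curve not contained in the support of $\cA$. Let $P$ be the image of $\OO_M$ under the left adjoint of the inclusion $\cA\subset D(X)$. For $F\in\cA$, part (1) shows that a local equation of $M$ is a non-zero-divisor on $\HH(F)$. So there are isomorphisms, natural in $F\in\cA$,
\begin{equation}\label{eq rep}
\Hom^\bullet(P,F)\cong\Hom^\bullet(\OO_M,F)\cong H^0\big(\HH(F)\otimes\OO_M(M)\big).
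\end{equation}
Hence a morphism in $\cA$ that vanishes on cohomology sheaves acts by zero on $\Hom^\bullet(P,-)$. If its source is $P$, then evaluating on $\mathrm{id}_P$ shows that the morphism is zero. Thus
$$
\Hom^\bullet(P,F)\to\Hom(T,\HH(F))
$$
is injective, and $\Ext^1(T,\HH(F))=0$ by Lemma \ref{lem ss}.

Let $g\colon\Hom^\bullet(P,F)\otimes P\to F$ be the evaluation map. By \eqref{eq rep}, the map $\HH(g)\otimes\OO_M$ is onto. So the support of $\coker\HH(g)$ misses $M$, and is therefore finite. But $\coker\HH(g)$ is a subsheaf of $\HH(\Cone g)$, which is pure by (1). Hence $\HH(g)$ is onto.

(3) By (2), the sheaf $T$ is rigid and its support is that of $\cA$. Now apply Proposition \ref{prop rigid}.
\end{proof}

\begin{cor}\label{cor -1}
Let $\cA\subset D(X)$ be an admissible subcategory whose support $Z$ is a union of $(-1)$-curves. Then these curves are pairwise disjoint, and $\cA$ is generated by one line bundle on each of them.
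\end{cor}
\begin{proof}
Let $T$ be the rigid sheaf of Theorem \ref{main3}, and let $D=D_1$ be its largest divisor in Proposition \ref{prop rigid}. Then $T$ is an $\OO_D$-module and $D_{\rm red}=Z$. The line bundles $N\in\Pic^0(D)$ with $T\otimes N\cong T$ form a subgroup. Since $T$ is rigid, this subgroup contains a neighbourhood of the identity, so it is all of $\Pic^0(D)$.

For each component $C$ of $Z$, choose a point of $C$ at which $Z$ is smooth. Let $M_C\subset D$ be the Cartier divisor cut out at that point by a curve germ transversal to $C$, and put $M=\sum_CM_C$. The line bundle $\omega|_D(M)$ has degree zero on every component, so it lies in $\Pic^0(D)$. Hence $T(-M)\cong T\otimes\omega$. By Proposition \ref{prop rigid}(3) we get $H^1(\sEnd T\,(-M))=0$. So the homomorphism of finite-dimensional algebras
$$
\End(T)\to\prod_C(\sEnd T)|_{M_C}
$$
is onto.

Lifting idempotents, we obtain $T=\bigoplus_CT_C$ with $T_C|_{M_{C'}}=0$ for $C'\neq C$. As $T_C$ is pure, it is supported on $C$. Suppose that two components of $Z$ meet at a point $x$. The indecomposable summand $\OO_{D,x}$ of $T_x$ is supported on both, so it cannot be a summand of any $(T_C)_x$. This is a contradiction.

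So the components are disjoint. By Lemma \ref{lem Pir}(2), $\cA$ is generated by exceptional objects $E_C$, one supported on each $C$. By Lemma \ref{lem ss}, the rigid sheaf $R=\HH(E_C)$ has $h^0(R,R)-h^2(R,R)=1$. If its divisors are $\lambda_jC$, then Proposition \ref{prop rigid}(3) gives $\sum_j(2j-1)\lambda_j=1$. So $R$ is a line bundle on $C$.
\end{proof}

\section{Classification of exceptional objects}
\noindent We now prove Theorems \ref{main2} and \ref{main1} and Corollary \ref{cor phantom}.

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{lem ss}(2), a non-zero object $E$ is exceptional if and only if $R=\HH(E)$ is rigid and $e=e_E$ satisfies the condition in (4).

Apply Proposition \ref{prop rigid} to $R$. At a point $x$, the summands $\OO_{X,x}$ and $\OO_{D_j,x}$ of $R_x$ are distributed among the modules $\HH^n(E)_x$. These modules have projective dimension at most one, so $E_x$ is the direct sum of its shifted cohomology modules. This proves (1) and (2). Since $h^0(R,R)-h^2(R,R)=1$, we also get (3).

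For (4), let $R\neq0$ be rigid. Call $e\in\Ext^2(R,R)$ \emph{good} if it satisfies the stated condition. The group $\Aut(R)$ acts on $\Ext^2(R,R)$ by conjugation, and the differential of the orbit map at $e$ is $f\mapsto fe-ef$. So the orbit of a good class is open. Therefore all good classes are conjugate, and the stabilizer of each consists of the scalars.

Suppose that a good class $e$ exists. If $e=0$, then $R$ itself is exceptional. Otherwise $te$ is good, and hence conjugate to $e$, for every $t\in\bC^*$. The stabilizer of the line $\bC e$ is then an extension of $\bC^*$ by the scalars, so it is a two-dimensional torus. Choose a cocharacter $\gamma$ of this torus with
$$
\gamma(t)\,e\,\gamma(t)^{-1}=t^{-1}e .
$$
Its weight decomposition $R=\bigoplus_nR^n$ satisfies $e\in\bigoplus_n\Ext^2(R^n,R^{n-1})$. By Lemma \ref{lem ss}(1) there is an object $E$ with $\HH^n(E)=R^n$ and $e_E=e$. This object is exceptional.

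Finally, let $E$ and $E'$ be exceptional with $\HH(E)\cong\HH(E')\cong R$. Since good classes are conjugate, we can choose these isomorphisms so that $e_E=e_{E'}$. The two gradings of $R$ give cocharacters $\gamma$ and $\gamma'$ such that $\gamma(t)^{-1}\gamma'(t)$ fixes $e_E$, and is therefore a scalar. So the gradings differ by a constant. By Lemma \ref{lem ss}(1), $E'$ is a shift of $E$.
\end{proof}

\begin{lem}\label{lem general}
The surface $X$ is a fibre of a smooth projective family over a smooth connected variety whose very general fibre has the following property. If a connected union of smooth rational curves of negative self-intersection contains a $(-1)$-curve, then it consists of $(-1)$-curves.
\end{lem}
\begin{proof}
Write $X$ as an $n$-fold iterated blow-up of a minimal surface $Y$. Such iterated blow-ups form a smooth projective family over a smooth connected base, constructed by repeatedly blowing up the diagonal of the fibre square. Its general member is the blow-up of $Y$ at $n$ distinct general points. If $Y=\bF_e$, we first place $Y$ in a family over $\mathbb A^1$ with general member $\bF_0$ or $\bF_1$, and carry out the construction over $\mathbb A^1$. Let $X'$ be a very general fibre.

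If $X$ is rational, then $X'$ is $\bF_0$ or a blow-up of $\bP^2$ at very general points. Every rational curve of negative self-intersection on $X'$ is then a $(-1)$-curve \cite{dF}.

If $X$ is ruled and irrational, then every rational curve on $X'$ lies in a fibre of the ruling. Each singular fibre is a pair of $(-1)$-curves.

If $X$ is not ruled, then $Y$ contains at most countably many rational curves, and very general points avoid them. Since $K_Y$ is nef, the $(-1)$-curves of $X'$ are the exceptional curves. They meet no other rational curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take the family $\cX\to S$ of Lemma \ref{lem general}. After replacing $S$ by a connected affine \'etale neighbourhood of $0$, Lemma \ref{lem family} extends $\cA$ to an $S$-linear admissible subcategory $\fA$.

Let $\mathcal L$ be a relatively very ample line bundle, and let $\mathcal G$ be the projection of $\OO\oplus\mathcal L\oplus\mathcal L^{2}$ to $\fA$. Then $\mathcal G_s$ generates $\fA_s$ for every $s$. The complement of $\supp\mathcal G$ is open and meets $\cX_0$. So after shrinking $S$, every $\fA_s$ has proper support.

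Let $s$ be very general. By Theorem \ref{main3}(3), the support of $\fA_s$ consists of smooth rational curves of negative self-intersection. By Lemma \ref{lem Pir}(1) and adjunction, each connected component of the support contains a $(-1)$-curve. By Lemma \ref{lem general}, all these curves are therefore $(-1)$-curves. Corollary \ref{cor -1} shows that $\fA_s$ has the required form. Finally, we pull back to a smooth connected curve mapping to $S$ whose image contains $0$ and a very general point.

Now let $E$ be a torsion exceptional object. Since $\Hom(E,E[i])=0$ for $i<0$ and for $i=2$, it extends to a family of objects over an \'etale neighbourhood of $0$ \cite{Li}. After shrinking, every $E_s$ is torsion and exceptional. For very general $s$, the argument above applies to $\langle E_s\rangle$. So $E_s$ is a shift of a line bundle on a $(-1)$-curve.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor phantom}]
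Assume that $K_0(\cA)\otimes\mathbb Q=0$. If $p_g(X)>0$, then $\cA$ or ${}^\perp\cA$ is supported on the base locus of $|K_X|$, by Kawatani and Okawa \cite[Theorem 1.1]{KaO}. In the second case the projection of $\OO_X$ to $\cA$ has rank one, which contradicts our assumption. So we may assume that $\cA$ has proper support.

Take $\fA$ and $s$ as in Theorem \ref{main1}. Let $\mathcal L$ be a relatively ample line bundle, and let $\mathcal G$ be the left projection of $\mathcal L^{-k}$ to $\fA$. Then
$$
0=\chi(\mathcal G_0,\mathcal G_0)=\chi(\mathcal G_s,\mathcal G_s)=\sum_{i=1}^n\chi\big(\OO_{C_i}(k_i)\otimes\mathcal L^k\big)^2 .
$$
Taking $k\gg0$ shows that $n=0$, that is, $\fA_s=0$.

Let $\mathcal K$ be the kernel of the projection onto $\fA$, and let $q\colon\cX\times_S\cX\to S$ be the structure map. Put $\mathcal C=Rq_*R\sHom(\mathcal K,\mathcal K)$. This is a perfect complex on the curve $S$. By Lemma \ref{lem family}, its derived fibre at $t\in S$ computes $\mathrm{HH}^\bullet(\fA_t)$. Since $\fA_s=0$, the sheaf $\HH^0(\mathcal C)$ is torsion.

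The group $\mathrm{HH}^{-1}(\cA)$ surjects onto $\mathrm{Tor}_1(\HH^0(\mathcal C),\bC(0))$, so the latter vanishes. Hence $\HH^0(\mathcal C)$ is zero near $0$. The identity of $\mathcal K$ is a section of this sheaf. So $\mathcal K_0=0$ and $\cA=0$, a contradiction.
\end{proof}

\end{document}
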